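# $k$-Lean Tree Decompositions in Single-Exponential Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a $k$-lean tree decomposition of a graph with $n$ vertices and $m$ edges in time $2^{O(k)}n+O(m)$. This improves Korhonen's bound of $k^{O(k^2)}n+O(m)$ and reaches a goal posed by Anand, Lee, Long, and Saranurak. In particular, unbreakable tree decompositions with optimal parameters can be computed within the same time. We also show that the dependence on $k$ cannot be polynomial unless $\mathsf P=\mathsf{NP}$.

## 1 Introduction

Anand, Lee, Long, and Saranurak [ALLS26] recently set the following target for algorithms that decompose graphs along small separators:

> "We believe that the ideal and final goal in this line of work would be to obtain a $k$-lean decomposition in time $k^{O(k)}m$ or even $2^{O(k)}m$."

This paper attains the stronger of the two bounds.

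**Lean tree decompositions.** An *adhesion* of a tree decomposition $(T,\beta)$ is the intersection of two adjacent bags. The decomposition is *$k$-lean* if

1. all adhesions have fewer than $k$ vertices, and
2. whenever $X_1\subseteq\beta(t_1)$ and $X_2\subseteq\beta(t_2)$ can be separated by $\ell<\min(k,|X_1|,|X_2|)$ vertices, some adhesion on the path from $t_1$ to $t_2$ has at most $\ell$ vertices.

The case $t_1=t_2$ is included. The notion is due to Carmesin, Diestel, Hamann, and Hundertmark [CDHH14], building on [Tho90, BD02]. Korhonen [Kor25] computed such decompositions in time $k^{O(k^2)}n+O(m)$.

**Theorem 1.1.** *A $k$-lean tree decomposition of a graph with $n$ vertices and $m$ edges can be computed deterministically in time $2^{O(k)}n+O(m)$.*

The reductions of [Kor25, Section 4] transfer this bound to the connectivity problems treated there.

**Unbreakable tree decompositions.** A vertex set is *$(s,k)$-unbreakable* if no vertex cut of order less than $k$ has at least $s$ of its vertices on each side. Decompositions with unbreakable bags were introduced in [CLP+19]. Cygan et al. [CKL+21] obtained optimal parameters in time $k^{O(k)}n^{O(1)}$ and asked for $2^{O(k)}n^{O(1)}$.

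The randomized algorithm of [ALLS26] takes time $k^{O(k)}m\log^{O(1)}n$ and loses constant factors in the parameters. Kumabe [Kum26] and Anand, Kipouridis, and Węgrzycki [AKW26] reached $2^{O(k)}n^{O(1)}$ for the weaker notion of edge-unbreakability, also with constant-factor losses. Theorem 1.1 answers the question of [CKL+21] without these losses.

**Corollary 1.2.** *In time $2^{O(k)}n+O(m)$ one can compute a tree decomposition whose adhesions have size less than $k$ and whose bags are $(i,i)$-unbreakable for all $i\le k$.*

**The dependence on $k$.** We do not optimize the base of the exponent, but a superpolynomial dependence is needed.

**Proposition 1.3.** *Computing a $k$-lean tree decomposition is NP-hard. An algorithm with running time $2^{o(k)}n^{O(1)}$ would solve Minimum Bisection on $N$-vertex cubic graphs in time $2^{o(N)}$.*

**Our techniques.** We keep Korhonen's outer framework, which consists of his generalization of Bodlaender's compression and his use of doubly well-linked separations. We list important separators locally, as proposed in [ALLS26], using deterministic local flows in the manner of [OZ14, NSY19].

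There are two main new ingredients. The first is a covering lemma for disconnected violations of leanness. It plays the role that random sampling of important separators plays in [MR14, LM13]. The second is a potential function that makes all necessary improvements local. This is an instance of non-oblivious local search [KMSV98], and its analysis uses region growing [LR99].

**Organization of the paper.** Section 2 is an overview, and Section 3 collects preliminaries. Section 4 derives the results from two main lemmas. The first is proved in Sections 5–7 and the second in Section 8.

## 2 Overview

Most of the work concerns a graph in which every vertex cut of order less than $k$ has a recognizable small side. We look for the central bag $W$. It must admit no *violator*, meaning a small side $D$ with $|N(D)|<k$ and $|D\cap W|>|N(D)\setminus W|$. Given a violator, we can shrink $W$ by exchanging $D\cap W$ for $N(D)$.

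**Finding violators.** Connected violators are found through important separators. Disconnected ones are harder, because their components can share neighbors. We construct a few vertex sets such that the components of a minimal violator are components of one of them. A minimum cut computation then selects a profitable union of components. This union may have many neighbors, which is harmless as long as each component has few.

**Making the search local.** A violator may be a chain of about $k$ components, joined through *hubs* at which there are about $k$ ways to continue. The area to search then has size $k^{\Theta(k)}$.

We therefore reward the algorithm for moving hubs into $W$. The total reward stays bounded, because hubs can be created only slowly. If a violator has few hubs, it lies in an area of size $2^{O(k)}$. If it has many, their reward pays for cutting it into pieces that lie in such areas. One of these pieces is profitable, although exchanging it may enlarge $W$.

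**Reaching unbreakable graphs.** We expand a hierarchy of well-linked sets from the top down, and restore unbreakability by local splits after every expansion.

## 3 Preliminaries

We work on a word RAM. Section 8 needs a dictionary keyed by $O(k)$-tuples of integers. We use a trie with lazily initialized arrays [AHU74, Exercise 2.12], which takes $k^{O(1)}$ time per operation. Its address range is $2^{O(k)}n^{O(1)}$, although only $2^{O(k)}n$ cells are accessed.

Write $V=V(G)$ and $\|G\|=|V|+|E(G)|$. For $D\subseteq V$, let $N(D)$ be its set of neighbors outside $D$, and let $N[D]=D\cup N(D)$. Connectivity and components of $D$ refer to $G[D]$.

A *vertex cut* is a pair $(A,B)$ with $A\cup B=V$ and no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. The *meet* and *join* of $(A,B)$ and $(A',B')$ are $(A\cap A',B\cup B')$ and $(A\cup A',B\cap B')$. The order is submodular under these operations. The function $D\mapsto|N(D)|$ is also submodular.

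A *witness* for a tree decomposition consists of a vertex cut $(A,B)$ of order $\ell<k$ and nodes $t_1,t_2$ such that $A\cap\beta(t_1)$, $B\cap\beta(t_2)$, and all adhesions between $t_1$ and $t_2$ have more than $\ell$ vertices. A decomposition with adhesions smaller than $k$ is $k$-lean exactly when it has no witness.

Call a decomposition $\mathcal T$ *coarse* if its bags are $(2k,k)$-unbreakable and its adhesions have size at most $2k$. Its total size is denoted by $\|\mathcal T\|$.

**Lemma 3.1** ([Kor25, Section 5]). *Suppose that a coarse decomposition can be turned into a $k$-lean one in time $f(k)(\|G\|+\|\mathcal T\|)$. Then a $k$-lean decomposition can be computed from scratch in time $f(k)k^{O(1)}n+O(m)$.*

**Lemma 3.2** ([Kor25, Section 15.4], after [BD02]). *There is a polynomial-time refinement operation with the following properties. It takes a decomposition with adhesions smaller than $k$ and a witness minimizing the distance between $t_1$ and $t_2$. It returns a decomposition with adhesions smaller than $k$. Starting from a single bag, it can be applied only $2^{O(k)}n$ times, and every resulting decomposition has size $2^{O(k)}n$.*

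Fix a vertex $v$ and a set of *sinks*. A connected sink-free set $L\ni v$ is *important* if every connected sink-free proper superset has more neighbors. Every connected sink-free set containing $v$ lies in an important set with no more neighbors.

**Lemma 3.3** ([Mar06, CLL09]). *At most $4^j$ important sets have at most $j$ neighbors. They can be listed in time $4^j\|G\|^{O(1)}$.*

**Lemma 3.4** ([NN93]). *Given a set $U$ and an integer $\ell$, one can compute in time $2^{O(\ell)}|U|^{O(1)}$ a list of subsets of $U$ with the following property. For a uniformly random entry $Y$ and all $T'\subseteq T\subseteq U$ with $|T|\le\ell$,*
$$2^{-|T|-1}\le\Pr[Y\cap T=T']\le 2^{-|T|+1}.$$

## 4 Roadmap

### 4.1 Cores

We call $(G,X,s)$ *anchored* in either of two situations:

* **(a)** $X$ is a $(k,k)$-unbreakable set of $3k$ vertices, and $s=n$.
* **(b)** $X=V$ is $(s,k)$-unbreakable, $s\ge k$, and $n\ge3ks^2$.

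A vertex cut $(A,B)$ is *light* if its order is less than $k$ and $|A\cap X|<|X|/3$. In both situations, every vertex cut of order less than $k$ is light in one of its two orientations. This implies:

**(L)** A vertex cut of order less than $k$ is light if its first side is covered by the first sides of two light cuts.

A set $D$ is *light* if $(N[D],V\setminus D)$ is light. Every light set satisfies $|N[D]|<s$.

A set $W$ is *admissible* if every component of $G-W$ is light. We call the vertices of $W$ *terminals* and the components of $G-W$ *regions*. Put
$$\operatorname{gain}(D)=|N[D]\cap W|-|N(D)|=|D\cap W|-|N(D)\setminus W|.$$
A *violator* is a light set of positive gain. A *core* is an admissible set without violators.

**Main Lemma 4.1.** *A core of an anchored graph can be computed in time $2^{O(k)}s^{O(1)}\|G\|$.*

For a region $K$, let $G_K$ be $G[N[K]]$ with $N(K)$ made into a clique. The next lemma adapts an argument from [Kor25, Section 15.1].

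**Lemma 4.2.** *Let $W$ be a core. For every region $K$, take a $k$-lean decomposition $\mathcal T_K$ of $G_K$ and a node $r_K$ whose bag contains $N(K)$. Joining all $r_K$ to a new node with bag $W$ gives a $k$-lean decomposition of $G$.*

*Proof.* The new adhesions are the sets $N(K)$, which are smaller than $k$. Every light cut $(A,B)$ satisfies
$$|A\cap W|-|A\cap B|\le\operatorname{gain}(A\setminus B)\le0.\tag{1}$$

Suppose that $(A,B,t_1,t_2)$ is a witness, oriented so that $(A,B)$ is light. By (1), $t_1$ belongs to some $\mathcal T_K$.

The join of $(A,B)$ and $(N[K],V\setminus K)$ has order at least $|N(K)|$. Otherwise it would be light by (L), and would contradict (1) because its first side contains $N(K)\subseteq W$. Hence their meet has order at most $|A\cap B|$.

The second side of the meet contains $N(K)$, so the meet restricts to a vertex cut of $G_K$. If $t_2$ belongs to $\mathcal T_K$, this cut is a witness for $\mathcal T_K$ with $t_1,t_2$. Otherwise $|N(K)|>|A\cap B|$, and it is a witness with $t_1,r_K$. ∎

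**Lemma 4.3.** *A $k$-lean decomposition of any graph can be computed in time $2^{O(k)}n^{O(1)}$.*

*Proof.* Run the process of Lemma 3.2. If all bags have fewer than $3k$ vertices, flow computations between all pairs of subsets of bags find the required witness or prove leanness.

Otherwise, take $3k$ vertices $X$ of one bag and test in the same way whether $X$ is $(k,k)$-unbreakable. If it is not, we obtain a witness with $t_1=t_2$. If it is, abandon the process, compute a core $W$ in situation (a), recurse on the graphs $G_K$, and apply Lemma 4.2.

We have $|W|\ge k$. Otherwise $(W,V)$ is light, and moving the regions to its first side one at a time shows by (L) that $(V,W)$ is light, which is impossible. Since $|N[K]|-k+1\le|K|$, induction shows that at most $\max(0,n-k+1)$ calls compute a core. ∎

### 4.2 Unbreakable graphs

**Main Lemma 4.4.** *From a coarse decomposition $\mathcal T$ of $G$, one can compute in time $2^{O(k)}(\|G\|+\|\mathcal T\|)$ a collection of $(2^{O(k)},k)$-unbreakable graphs of total size $k^{O(1)}\|G\|$. Any $k$-lean decompositions of these graphs can be combined into one of $G$, in time linear in $k\|G\|$ plus their total size.*

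### 4.3 Putting things together

*Proof of Theorem 1.1.* By Lemma 3.1 and Main Lemma 4.4, it suffices to handle an $(s,k)$-unbreakable graph with $k\le s\le2^{O(k)}$ in time $2^{O(k)}\|G\|$.

If $n<3ks^2$, use Lemma 4.3. Otherwise compute a core in situation (b). There are at most $n$ graphs $G_K$, each with fewer than $s$ vertices. Apply Lemma 4.3 to each, and then Lemma 4.2. ∎

*Proof of Proposition 1.3.* Minimum Bisection is NP-hard on cubic graphs [BCLS87]. Let $F$ be cubic with $N$ vertices, and let $e(C)$ count the edges incident with $C\subseteq V(F)$. If $|C|=N/2$, the cut of $C$ has $2e(C)-3N/2$ edges. It therefore suffices to find, for each $r\le|E(F)|$, a largest $C$ with $e(C)\le r$.

Let $G$ have one clique on $V(F)$ and another clique $Q$. The latter consists of $E(F)$, a copy of $V(F)$, and one extra vertex. Join each $v\in V(F)$ to its copy and to its incident edges. Set $k=N+r+1\le|Q|$. Every nonempty $C\subseteq V(F)$ has $|N_G(C)|=N+e(C)$.

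In a $k$-lean decomposition, take a bag $W\supseteq Q$ and put $I=V(F)\setminus W$. If $I$ is nonempty, then $N_G(I)$ lies in an adhesion. Thus $e(I)\le r$. A larger set $C$ with $e(C)\le r$ would satisfy
$$|N_G[C]\cap W|=|N_G[C]|-|I|>|N_G(C)|.$$
Since $Q$ avoids $C$, this gives a witness at the bag $W$. Hence $I$ is optimal. Both $k$ and $|V(G)|$ are $O(N)$. ∎

## 5 Listing connected light sets

In Sections 5–7, $(G,X,s)$ is anchored. A *chip* is a connected light set. It is *closed* if every chip properly containing it has more neighbors. Every chip lies in a closed chip with no more neighbors.

For $P\subseteq N(U)$, let $\rho(U,P)$ be the minimum of $|N(D)|$ over light sets $D\supseteq U$ disjoint from $P$. It is $\infty$ if there is no such set.

**Lemma 5.1.** *If $|U|\le s$ and $|P|\le k$, then $\rho(U,P)$ and a minimizer can be computed in time $2^{O(k)}s^{O(1)}$.*

*Proof.* In situation (a), try all sets of $2k+1$ vertices of $X$ that $N[D]$ must avoid, and compute a minimum cut for each.

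In situation (b), minimize
$$\phi(D)=s^2|N(D)\setminus P|+\sum_{u\in D}(\deg u+1)$$
over all $D\supseteq U$ disjoint from $P$. For a light set the sum is less than $s^2$, so $\phi(D)<(k-|P|)s^2$. Conversely, this inequality implies $|N(D)|<k$ and $|D|<ks^2$, so $D$ is light by unbreakability. Thus $\rho$ is finite exactly when the minimum is below this threshold, and then a minimizer of $\phi$ attains $\rho$.

This is a minimum cut problem on $G-P$. Split each vertex $u$ into an arc $u^-u^+$ of capacity $s^2$, and join $u^+$ to the sink with capacity $\deg u+1$. Add infinite arcs $u^+v^-$ for adjacent $u,v$, and from the source to $u^+$ for $u\in U$.

At most $ks^2$ augmentations are needed. Each search stops upon reaching an unsaturated sink arc. It therefore scans adjacency lists only at vertices with saturated sink arcs, and these lists have total length at most $ks^2$. ∎

**Lemma 5.2.** *Each vertex $v$ lies in at most $4^k$ closed chips. They can be listed in time $2^{O(k)}s^{O(1)}$.*

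*Proof.* We use the standard branching for important separators. A state $(U,P)$ has $U$ connected and $P\subseteq N(U)$. It represents the closed chips that contain $U$ and avoid $P$. Start with $(\{v\},\emptyset)$. Discard states with $\rho=\infty$, and output $U$ if $P=N(U)$. Otherwise choose $u\in N(U)\setminus P$.

Suppose that $\rho(U+u,P)=\rho(U,P)$, and let $D$ be a connected minimizer for $(U+u,P)$. Every represented chip $C$ has $|N(C\cap D)|\ge|N(D)|$. By submodularity and (L), $C\cup D$ is a chip with at most $|N(C)|$ neighbors. Thus $u\in C$, and we add $u$ to $U$.

Otherwise branch into $(U+u,P)$ and $(U,P+u)$. Both branches increase $\rho+|P|$, which is below $2k$ in surviving states. So there are at most $4^k$ outputs. They are chips, and they include all closed chips containing $v$. Pairwise comparison removes the others. ∎

## 6 Covering a violator

### 6.1 Minimal violators

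In a graph $H$, a *$(P,Q)$-cut* is a vertex cut $(A,B)$ with $P\subseteq A$ and $Q\subseteq B$. Let $\kappa(P,Q)$ be the minimum order. The minimum cuts are closed under meets, so there is a least one, $(A,B)$. Put $M(P,Q)=A\setminus B$. We use four standard facts.

* **(M1)** If $P\subseteq P'$ and $Q\supseteq Q'$, then $M(P,Q)\subseteq M(P',Q')$. Indeed, the meet and join of the two least cuts are minimum cuts for the respective pairs.
* **(M2)** $M(P,Q)$ and $M(Q,P)$ are disjoint, since the latter lies in $B\setminus A$.
* **(M3)** $M(P,B)=M(P,Q)$, and $\kappa(P,Q+u)>\kappa(P,Q)$ for every $u\in M(P,Q)$.
* **(M4)** By Menger's theorem, each vertex of $A\cap B$ has a path to $Q$ whose other vertices lie in $B\setminus A$. Hence every vertex of $B$ that has a path to $Q$ has one avoiding $M(P,Q)$.

A *minimal violator* is a violator $D$ that minimizes $|N(D)|$, and subject to that $|D|$.

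**Lemma 6.1.** *Let $W$ be admissible, suppose that no chip is a violator, and let $D$ be a minimal violator.*

1. *We have $|N[D]\cap W|<2k$, and every component of $D$ contains a terminal. The components cannot be divided into two nonempty classes with no common non-terminal neighbor.*
2. *For a region $K$, put $P_0=K\cap N(D\cap W)$ and $Q_0=K\cap N(W\setminus N[D])$. Then $(K\cap N[D],K\setminus D)$ is the least minimum $(P_0,Q_0)$-cut of $G[K]$.*

*Proof.* Every proper union of components of $D$ has nonpositive gain, so its closed neighborhood contains fewer than $k$ terminals. As $D$ is disconnected, two such unions cover it. Deleting a terminal-free component does not decrease the gain. Gains add over classes with no common non-terminal neighbor. This proves 1.

The pair in 2 is a $(P_0,Q_0)$-cut of order $|N(D)\cap K|$. Let $D'=(D\setminus K)\cup M(P_0,Q_0)$. It has the same terminals as $D$, and its neighbors outside $K$ lie in $N(D)$. It has at most $\kappa(P_0,Q_0)$ neighbors in $K$. Since $N[D']\subseteq N[D]\cup N[K]$, it is a violator by (L). Minimality gives first $\kappa(P_0,Q_0)=|N(D)\cap K|$ and then $M(P_0,Q_0)=D\cap K$. ∎

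### 6.2 Patterns

A *pattern* colors each vertex red, blue, or green, and declares some vertices *open*. For a region $K$, run the following process in $G[K]$, breaking ties in a fixed way.

1. Let $P$ and $Q$ be the sets of vertices of $K$ adjacent to red terminals and to green terminals, respectively.
2. While some open $y\in K\setminus M(P,Q)$ has a neighbor $u\in M(P,Q)$, add $u$ to $Q$.
3. Return $Z_K=M(P,Q)$.

Let $Z$ consist of the red terminals and all sets $Z_K$. Note that $Z_K$ depends only on the pattern on $N[K]$.

Irrelevant red terminals may push $Z_K$ too far. We control this with a differential inequality known from percolation theory; see [Gri06, Section 2.5].

**Lemma 6.2.** *Let $\mathcal B$ be a down-closed family containing at least half of all subsets of a finite set. Let $t(R)$ be the least number of elements whose deletion puts $R$ into $\mathcal B$. If $R$ contains each element independently with probability $1/4$, then $\mathbb E\,t(R)\le\ln2$.*

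*Proof.* Let $\mu(p)=\Pr[R\in\mathcal B]$ when elements are included with probability $p$. Both $t(R)$ and $|R|-t(R)$ are increasing in $R$, while $1_{\mathcal B}$ is decreasing. Harris's inequality [Har60] gives
$$p(1-p)\mu'(p)=\operatorname{Cov}(|R|,1_{\mathcal B})\le\operatorname{Cov}(t,1_{\mathcal B})=-\mu(p)\,\mathbb E_pt.$$
Thus $-(\ln\mu)'\ge4\,\mathbb E_{1/4}t$ on $[1/4,1/2]$. Integrate and use $\mu(1/2)\ge1/2$. ∎

**Lemma 6.3.** *Given only $U\subseteq V$ and $k$, one can compute in time $2^{O(k)}|U|^{O(1)}$ a list of patterns on $U$ with the following property. For all $W$ and $D$ as in Lemma 6.1, some listed pattern extends to a pattern on $V$ with $D\subseteq Z$ and $N(D)\cap Z=\emptyset$.*

*Proof.* Apply Lemma 3.4 with $\ell=15k$. Any five entries $Y_1,\dots,Y_5$ define a pattern. The non-green vertices are $Y_1\cap Y_2\cap Y_3$, those among them in $Y_4$ are red, and $Y_5$ is the open set. Extending the entries by independent fair coins outside $U$ preserves the guarantee of Lemma 3.4. So we may choose the $Y_i$ as subsets of $V$.

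Put $S=N(D)$, $T=N[D]\cap W$, and $O=W\setminus T$. For a region $K$, put $K'=K\setminus N[D]$. By Lemma 6.1 and (M4), every $x\in S\cap K$ has a path to some $w_x\in O$ with all inner vertices in $K'$. If there is an inner vertex, call the first one $x^+$.

*Choosing the colors.* For $R\subseteq O\cap N(K)$, define in the graph $G[K']$
$$M'(R)=M\bigl(K'\cap N(R),\,K'\cap N(O\setminus R)\bigr).$$
By (M1) and (M2), the family $\mathcal B_x=\{R:x^+\notin M'(R)\}$ satisfies Lemma 6.2. Let $t_x$ be the corresponding function.

Draw $Y_1,Y_2$ independently, each conditioned on containing $T$. Since $|T\cup N(K)|<3k$, each trace on $O\cap N(K)$ has at most four times its uniform probability. Therefore
$$\mathbb E\,t_x(Y_1\cap Y_2\cap O\cap N(K))\le16\ln2<12.$$
Fix $Y_1,Y_2$ so that these values sum to at most $12k$ over all $x$.

Choose $Y_3\supseteq T$ avoiding the corresponding deleted elements and all $w_x$. This prescribes at most $15k$ memberships. Choose $Y_4$ containing $D\cap W$ and avoiding $S\cap W$. Now $D\cap W$ is red, $S\cap W$ is blue, and every $w_x$ is green. Also, the non-green part of $O\cap N(K)$ belongs to $\mathcal B_x$ whenever $x\in S\cap K$ and $x^+$ exists.

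*A nearly minimum cut.* Fix $K$, and let $P,Q$ be the initial sets of its process. Let $M'=M(P\cap K',Q\cap K')$, computed in $G[K']$. All red neighbors of $K'$ lie in $O$, so (M1) shows that $M'$ contains no $x^+$.

Put $Q^*=K\setminus(D\cup M')$, which contains $Q$. By (M4), each $x\in S\cap K$ is the end of a path $L_x\subseteq Q^*$ that starts in $Q$ and meets $N[D]$ only in $x$.

Take the least cut defining $M'$. Add $K\cap N[D]$ to its first side and $S\cap K$ to its second side. This gives a $(P,Q^*)$-cut of $G[K]$, and hence
$$\kappa(P,Q^*)\le\kappa(P,Q)+|S\cap K|.\tag{2}$$

*Choosing the open vertices.* Start with $Q_1=Q$. While $M(P,Q_i)$ contains some $x\in S$, let $u_i$ be the first vertex of $L_x$ in $M(P,Q_i)$. Let $y_i$ be its predecessor on $L_x$, and put $Q_{i+1}=Q_i+u_i\subseteq Q^*$. By (M3) and (2), there are at most $|S\cap K|$ rounds. Over all regions we obtain fewer than $k$ vertices $y_i$, none of them in $S$. Choose $Y_5$ containing them and avoiding $S$.

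We claim that every $Q_i$ avoids $Z_K$. This holds for $i=1$. If it holds for $i$, then $Z_K=M(P,K\setminus Z_K)\subseteq M(P,Q_i)$ by (M3) and (M1). So the open vertex $y_i$ is outside $Z_K$, and the stopping rule of the process gives $u_i\notin Z_K$. For the last $Q_i$, the same inclusion yields $Z_K\cap S=\emptyset$.

Finally, the set $Q$ of the actual process always avoids $D$. This is true initially. As long as it is true, Lemma 6.1 gives
$$M(P,Q)\supseteq M(P_0,K\setminus D)=D\cap K.$$
An open vertex outside $M(P,Q)$ is then outside $N[D]$, so it has no neighbor in $D$. Thus the invariant persists, and $D\cap K\subseteq Z_K$. ∎

## 7 Computing a core

We now prove Main Lemma 4.1. The algorithm starts with $W=V$ and keeps $W$ admissible. Vertices of degree at least $s$ lie in no light set, so they always remain terminals.

### 7.1 Moves

Let $D$ be any set whose components are light. The *move along $D$* starts with $(A,B)=(N[D],V\setminus D)$. It applies the following replacements as long as one of them lowers the order:

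* join with $(N[C],V\setminus C)$, for a component $C$ of $D$;
* meet with $(V\setminus K,N[K])$, for a region $K$.

Throughout, $A\subseteq N[D]$, $A\setminus B\subseteq D$, and $A\cap W=N[D]\cap W$. The move then replaces $W$ by
$$W'=(W\setminus A)\cup(A\cap B).$$
It *touches* the vertices of $(A\cap W)\cup(A\cap B)$, which include all vertices that change status. Only regions meeting $N[D]$ matter, so a move takes time $(s|D|)^{O(1)}$.

**Lemma 7.1.** *The set $W'$ is admissible.*

*Proof.* By submodularity, the meet of the final cut with $(N[C],V\setminus C)$ has order at most $|N(C)|$. So $C\setminus B$ is light. Likewise, its join with $(V\setminus K,N[K])$ has order at most $|N(K)|$. So $K\setminus A$ is light. Every component of $G-W'$ is a component of one of these sets. ∎

### 7.2 Flowers

We record hubs at *levels* $j=1,\dots,k$. Put $d_j=2^{10j}$.

A *petal* at a vertex $x$ is a set $L\cup\{w\}$ avoiding $x$, where $w$ is a terminal of degree less than $s$. It has one of two forms:

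* $L=\emptyset$ and $w$ is adjacent to $x$. The *mark* of the petal is $w$.
* $L$ is a connected set of non-terminals adjacent to both $x$ and $w$. The *mark* is a chosen neighbor of $x$ in $L$.

A *$j$-flower* consists of a vertex, called a *$j$-center*, and disjoint petals at it, called *$j$-petals*. We store at most one $j$-flower per vertex. For a set $C$, let $\Lambda_j(C)$ consist of the vertices of $N(C)$ that are non-terminals or are centers of $j$-flowers with a mark in $C$. Also put $\Lambda_0(C)=N(C)\setminus W$.

A petal $L\cup\{w\}$ is *available* at level $j$ if

* $L$ contains no $j$-center,
* $|\Lambda_j(L)|\le j$, and
* $w$ lies in fewer than $16^j$ stored $j$-petals.

**Creating flowers.** For a non-terminal $x$ that is not a $j$-center, the procedure $\operatorname{Try}(x,j)$ starts with $\Sigma=\emptyset$. In each round it chooses an available petal at $x$ that avoids $\Sigma$, with $L$ inclusion-minimal. It adds $w$, the mark, and $\Lambda_j(L)$ to $\Sigma$.

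The chosen petals are disjoint. Indeed, a later set $L'$ meeting $L$ would avoid the mark and all non-terminal neighbors of $L$. It would be a proper subset of $L$, contradicting minimality.

If $d_j$ rounds succeed, we store the new $j$-flower and delete all $j$-petals containing $x$. Otherwise we store $\Sigma_j(x)=\Sigma$. This set has size at most $(j+2)d_j$ and meets every available petal at $x$.

To implement the procedure, let $G_j$ be $G-W$ together with the terminal $j$-centers, each joined to its non-terminal marks. Then $N_{G_j}(L)=\Lambda_j(L)$. To test for an available petal avoiding a given set, apply Lemma 3.3 from each non-terminal neighbor of $x$. The sinks are $x$, the $j$-centers, and the given set. Forbidding the vertices of the region one at a time then yields a minimal $L$. The total time is $2^{O(k)}s^{O(1)}$.

**Deleting flowers.** A move deletes every petal containing a touched vertex. A $j$-flower left with fewer than $d_j/2$ petals is deleted entirely. A flower may survive when its center becomes a terminal. On the other hand:

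**(F)** If a terminal becomes a non-terminal, every petal adjacent to it is deleted.

To see this, note that the terminal lies in $A\setminus B$, so the petal meets $A$. The petal is connected and contains a terminal, so it meets $A\cap B$ or $A\cap W$.

**Lemma 7.2.** *The following hold at all times.*

1. *A non-terminal lies in at most $j4^j$ $j$-petals. Every vertex lies in at most $16^j$ of them.*
2. *Any set $D$ contains at most $2|(D\cap W)\cup N(D)|/64^j$ $j$-centers.*
3. *If the moves have made $\tau$ touches in total, at most $4(n+\tau)/64^j$ $j$-flowers have been created.*

*Proof.* For every stored $j$-petal, $L$ still contains no $j$-center, because creating a center deletes the petals through it. Also, $\Lambda_j(L)$ never grows. This follows from (F) and the fact that flowers are created only at non-terminals.

Fix a non-terminal $y$ that lies in a $j$-petal. Apply Lemma 3.3 in $G_j$ from $y$, with the $j$-centers as sinks. The center of every $j$-petal through $y$ is a neighbor of one of the listed sets. Distinct petals through $y$ have distinct centers, which gives the bound $j4^j$. For terminals, the bound follows from availability. This proves 1.

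Every petal whose center is in $D$ meets $(D\cap W)\cup N(D)$. Every flower has at least $d_j/2$ petals. Together with 1, this proves 2.

Suppose that $r$ $j$-flowers have been created. Each either still has $d_j/2$ petals, or has lost that many to touches and new centers. By 1, $rd_j/2\le16^j(n+\tau+r)$, which gives 3. ∎

For a non-terminal $x$, let $h(x)$ be the largest $j$ for which $x$ is a $j$-center, or $0$ if there is none. Put $h(x)=0$ for terminals. A new $j$-flower uses $d_j$ terminals adjacent to one region, so $d_j<k$. In particular, $h(x)^3<k$. Define the integer
$$\operatorname{val}(D)=4k\operatorname{gain}(D)+\sum_{x\in N(D)}h(x)^3-|N[D]\cap W|-|N(D)|.$$
Every violator has positive value. A set of positive value may have negative gain.

**Lemma 7.3.** *Any sequence of moves along sets of positive value has $O(kn)$ moves and $O(kn)$ touches.*

*Proof.* Say that a move *collects* $h(x)^3$ for each $x\in W'\setminus W$. By (F), the center of a given flower becomes a terminal at most once. By Lemma 7.2(3), the total amount collected is at most
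$$\sum_j\frac{4j^3(n+\tau)}{64^j}\le\frac{n+\tau}2.$$

Consider a move along $D$ with $r$ replacements. It satisfies $|W|-|W'|\ge\operatorname{gain}(D)+r$, and it touches at most $|N[D]\cap W|+|N(D)|$ vertices.

A non-terminal of $N(D)$ can leave $A\cap B$ only through a meet involving its region $K$. By Lemma 7.2(2), $\sum_{x\in K}h(x)^3\le k$. So the move collects at least $\sum_{x\in N(D)}h(x)^3-rk$. It follows that
$$4k(|W|-|W'|)+\text{collected}-\text{touches}\ge\operatorname{val}(D)\ge1.$$
Summing over $q$ moves gives $q+\tau\le4kn+(n+\tau)/2$. ∎

The flowers are *stable* if, for every non-terminal $x$ and every level $j$ at which $x$ is not a center, $\Sigma_j(x)$ meets all currently available petals at $x$. The *$j$-seeds* of such an $x$ are the vertices of $\Sigma_j(x)$. The *$j$-seeds* of a terminal $j$-center are its marks. Given $x$, a level $j$ and a $j$-seed can be specified with $O(j)$ bits.

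### 7.3 Exploration

The following procedure takes a start vertex and a string of advice bits. It keeps a work list, initially containing the start vertex, and a set $P$, initially empty. Let $R$ be the set of terminals that have ever entered the work list.

To process a vertex $v$ from the list:

1. In $G-P$, with sinks $W\setminus(R\cup P)$, choose an important set $L\ni v$ and output it.
2. Put every non-terminal of $N_{G-P}(L)$ into $P$. Put each terminal of $N_{G-P}(L)$ either into $P$ or on the work list.
3. For each vertex just added to $P$, optionally put one of its seeds on the work list.

The advice makes all choices. The run aborts on invalid advice, or if a vertex of degree at least $s$ enters the list. By Lemma 3.3, a round uses $O(1+|N_{G-P}(L)|)$ bits, plus $O(j)$ bits per chosen $j$-seed.

Let $\operatorname{Ball}(v)$ be the union of all outputs over all advice strings of length $ck$, for a sufficiently large constant $c$. Step 1 only needs the vertices of $R$, the regions adjacent to them or containing $v$, and their neighbors. Thus $\operatorname{Ball}(v)$ can be computed in time $2^{O(k)}s^{O(1)}$.

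For the rest of this subsection and the next, assume that the flowers are stable and that $D$ is as in Lemma 6.1. Choose an inclusion-maximal $D^+\supseteq D$ with
$$D^+\cap W=D\cap W\qquad\text{and}\qquad|N(D^+)|<k.$$
A *group* is a nonempty intersection of $D$ with a component of $D^+$. Each group is a union of components of $D$, so there are fewer than $2k$ groups.

A group $C$ is *$j$-plain* if it contains no $j$-center and $|\Lambda_j(C)|\le j$. Every group is $k$-plain. Let $i(C)\ge0$ be least such that $C$ is $j$-plain for all $i(C)<j\le k$. The *links* of $C$ are the vertices of $\Lambda_{i(C)}(C)$. They lie in $N(D)$ and include all non-terminal neighbors of $C$.

Let $\Gamma$ be the graph on groups in which two groups are adjacent if they share a link. It is connected by Lemma 6.1.

**Lemma 7.4.** *If $x$ is a link of $C$, then $C$ contains a $j$-seed of $x$ for some $j\le i(C)+h(x)+1$.*

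*Proof.* If $x$ is a terminal, take $j=i(C)$. Otherwise take $j=\max(i(C),h(x))+1$. Then $x$ is not a $j$-center and $C$ is $j$-plain.

Follow a path from $x$ into $C$ until its first terminal $w$. Let $L$ be the component of $C\setminus W$ containing the inner vertices of this path, or $\emptyset$ if there are none. Then $L\cup\{w\}\subseteq C$ is a petal at $x$. The set $L$ contains no $j$-center, and $\Lambda_j(L)\subseteq\Lambda_j(C)$.

Consider a stored $j$-petal through $w$. If it lies in $C$, its center belongs to $\Lambda_j(C)$. Otherwise it contains a non-terminal of $N(C)$. By Lemma 7.2(1), there are at most $j+j^24^j<16^j$ such petals. So $L\cup\{w\}$ is available, and it meets $\Sigma_j(x)$. ∎

**Lemma 7.5.** *Let $C_0,\dots,C_r$ be an induced path in $\Gamma$, and let $x_a$ be a common link of $C_{a-1}$ and $C_a$. If $\sum_a h(x_a)\le5k$, then $C_r\subseteq\operatorname{Ball}(v)$ for every $v\in C_0$.*

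*Proof.* We first show that $\sum_a i(C_a)\le3k$. A group $C$ with $i(C)\ge1$ has more than $i(C)$ links or contains an $i(C)$-center. Since the path is induced, each vertex is a link of at most two of its groups. So groups of the first kind contribute at most $2k$. By Lemma 7.2(2), groups of the second kind contribute at most $\sum_j6kj/64^j\le k$.

We describe advice that keeps $R\subseteq D$ and $P\subseteq N(D^+)$. When processing $u\in D$, let $L$ be the component containing $u$ of $(D^+\setminus W)\cup R$. We claim that $L$ is important.

Write $N_{G-P}(L)=I\cup J$, where $I\subseteq N(D^+)$ consists of non-terminals and $J$ consists of sinks. Suppose that $L'\supseteq L$ is connected and sink-free in $G-P$, with no more neighbors than $L$. Since $J\subseteq N_{G-P}(L')$, we have $|N_{G-P}(L')\setminus J|\le|I|$. Moreover,
$$N(D^+\cup L')\subseteq\bigl(N(D^+)\setminus I\bigr)\cup\bigl(N_{G-P}(L')\setminus J\bigr).$$
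Thus $|N(D^+\cup L')|<k$. All terminals of $L'$ lie in $R$. Maximality of $D^+$ gives $L'\subseteq D^+$, and hence $L'=L$, as claimed.

Choose this $L$ in Step 1. In Step 2, put exactly the terminals belonging to $D$ on the work list. With these choices, every component of $D^+$ that is entered is eventually output completely, and all its neighbors enter $P$.

The link $x_a$ is adjacent to two components of $D^+$, so it lies outside $D^+$. When it enters $P$, choose the seed in $C_a$ given by Lemma 7.4. By induction, all groups on the path are output. Since $|R|+|P|<3k$, the advice has length
$$O\Bigl(k+\sum_a\bigl(i(C_a)+h(x_a)+1\bigr)\Bigr)=O(k).\qquad∎$$

### 7.4 A local part of a violator

**Lemma 7.6.** *There is a union $D'$ of groups with $\operatorname{val}(D')>0$ and with the following property. Some root group of $D'$ is joined to every group of $D'$ by a path as in Lemma 7.5 that uses only groups of $D'$.*

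*Proof.* Define $\eta\ge0$ by $\sum_{x\in N(D)}h(x)^3=k\eta^3$. Since $|N(D)|<k$, the power mean inequality gives
$$\sum_{x\in N(D)}h(x)\le k\eta,\qquad\sum_{x\in N(D)}h(x)^2\le k\eta^2.$$

We partition the groups into *clusters*. Given a connected induced subgraph of $\Gamma$, initially $\Gamma$ itself, form breadth-first layers from any root. Let $S_i$ be the set of links shared by layers $i-1$ and $i$. These sets are disjoint, because groups sharing a link form a clique. Put $c_i=\max_{x\in S_i}h(x)$.

Let $a$ be least with $c_1+\dots+c_a>2k$, and let $b$ be least with $c_{a+1}+\dots+c_b>2k$. If either does not exist, make the whole subgraph a cluster.

Otherwise Cauchy–Schwarz gives $b-a\ge4k/\eta^2$. So some $i\in(a,b]$ has $|S_i|\le\eta^2/4$. Make layers $0,\dots,i-1$ a cluster, and recurse on the remaining components. We call this a *cut* at $S_i$. In both cases, the breadth-first paths of the cluster are induced, and their chosen links have total $h$-value at most $5k$.

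After a cut, the vertices of $S_1,\dots,S_a$ are links of no remaining group. Their total $h$-value exceeds $2k$, so there are at most $\eta/2$ cuts. Hence the total size $q$ of the cut sets is at most $\eta^3/8$.

A cut at $S_i$ leaves at most $|S_i|$ components, so there are at most $q+1$ clusters. The number of clusters adjacent to a non-terminal of $N(D)$ is at most one plus the number of cut sets containing it. So the gains of the clusters sum to at least $1-q$. Summing over the clusters $D'$,
$$\sum_{D'}\Bigl(4k\operatorname{gain}(D')+\sum_{x\in N(D')}h(x)^3\Bigr)\ge4k(1-q)+8kq=4k(q+1).$$
Some summand is at least $4k$. For that cluster, $|N[D']\cap W|+|N(D')|<3k$, so its value is positive. ∎

### 7.5 The algorithm

*Proof of Main Lemma 4.1.* The procedure $\operatorname{Search}(v)$ first checks whether a closed chip containing $v$ is a violator, and returns it if so.

Otherwise it computes
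$$U_0=\bigcup_{u\in\operatorname{Ball}(v)}N[\operatorname{Ball}(u)].$$
Let $U$ consist of $U_0$ and the sets $N[K]$ for all regions $K$ meeting $U_0$. For each pattern on $U$ from Lemma 6.3, the procedure computes $Z\cap U_0$. It lists the light components $C$ of this set with $N[C]\subseteq U_0$.

The value of a union $D$ of listed components is $(4k-1)|D\cap W|$ minus a price for each neighbor of $D$. The price is $2$ for a terminal and $4k+1-h(x)^3>0$ for a non-terminal $x$. A union of maximum value is therefore found by one minimum cut computation. Its network joins the source to the components with their profits, the components to their neighbors with infinite capacity, and the neighbors to the sink with their prices.

The procedure returns a union of positive value if it finds one. It takes time $2^{O(k)}s^{O(1)}$.

*Scheduling.* Two vertices are *one step apart* if they lie in a common chip, or if they are adjacent and both have degree less than $s$. By Lemma 5.2, the vertices within three steps of a given vertex can be listed in time $2^{O(k)}s^{O(1)}$. An *event* at $v$ is a change in its terminal status, in a flower centered at it, or in the collection of petals containing it.

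Keep a queue, initially containing all vertices of degree less than $s$. Run $\operatorname{Search}$ on a queued vertex. If the search fails, remove the vertex. If it succeeds, keep the vertex queued and move along the returned set.

After a move, run $\operatorname{Try}$ at all applicable levels for all non-terminals within two steps of an event. Repeat this for the new events until none remain. The outcome of $\operatorname{Try}(x,j)$ depends only on the closed neighborhood of the region of $x$, so this restores stability. Then queue all vertices within three steps of any of these events.

By Lemmas 7.2 and 7.3, there are $O(kn)$ moves, touches, and created flowers. Each flower has fewer than $k$ petals, each of size less than $s$. So there are $s^{O(1)}n$ events, and the running time is as claimed.

*Correctness.* Suppose the queue is empty. If some chip were a violator, then so would be a closed chip containing it. The last search from a vertex of that closed chip would have succeeded, since any later change in its gain would have queued the vertex again. So no chip is a violator.

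Suppose that there is still a violator. Take a minimal one $D$ and the set $D'$ of Lemma 7.6, both in the final state. Consider the last search started from any vertex $v\in D'$. It failed, and no later event occurred within three steps of $D'$. So the following were the same then as in the final state:

* the status, seeds, and $h$-values of the vertices in $N[D']$;
* the regions meeting $N[D']$.

The runs constructed in Lemma 7.5 for paths inside $D'$ use only this information. Apply that lemma first from the group of $v$ to the root, and then from the root to each group. This shows that the search had $N[D']\subseteq U_0$.

Now apply Lemma 6.3 to its set $U$ and to the final $W$ and $D$. For some pattern that it tried, all components of $D'$ were listed components. Since $\operatorname{val}(D')>0$, the search would have succeeded, a contradiction. Thus $W$ is a core. ∎

## 8 From coarse decompositions to unbreakable graphs

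We now prove Main Lemma 4.4. Isolated vertices can be attached at the end as singleton bags, and graphs of constant size are trivial, so we exclude both.

### 8.1 Hypergraphs

Regard $G$ as a hypergraph whose hyperedge set $E$ consists of its vertices and its edges. In any hypergraph, the *border* $\partial A$ of a set $A$ of hyperedges consists of the vertices that occur both in $A$ and in its complement $\overline A$. The *order* $\lambda(A)=|\partial A|$ is symmetric and submodular. The set $A$ is *well-linked* if it has no bipartition into two sets of smaller order. Its *internal components* are its classes under connectivity through vertices outside $\partial A$.

A partition of $E$ is itself a hypergraph, with one hyperedge $\partial A$ for each member $A$. Its *primal graph* makes each of these borders a clique. We use four results from [Kor25].

* **(K1)** (Section 6.1.) Suppose that a subfamily of a partition consists of well-linked sets and is well-linked in the hypergraph of the partition. Then its union is well-linked.
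* **(K2)** (Section 7.1.) If $A$ has order $O(k)$ and hyperedges have size $O(k)$, one can verify that $A$ is well-linked, or find a violating bipartition, in time $2^{O(k)}|A|$.
* **(K3)** (Sections 8.1 and 9.) From a coarse $\mathcal T$ one can compute, in time $2^{O(k)}(\|G\|+\|\mathcal T\|)$, a rooted tree with $O(|E|)$ nodes and leaf set $E$. The set $E_t$ of leaves below a node $t$ has order at most $2k$, and its border is computed too. The children $c$ of any node satisfy the following:
  * At most three of them have the same border $\partial E_c$.
  * Every internal component of $E_c$ has border $\partial E_c$.
  * If $\lambda(F)<k$, then $F$ or $\overline F$ covers fewer than $2k$ vertices of $\bigcup_c\partial E_c$.
* **(K4)** (Section 14.) Consider a tree with leaf set $E$ and internal degrees at least three. Each internal node defines a partition of $E$. Suppose that every edge between internal nodes divides $E$ into two well-linked sets of order less than $k$. Then $k$-lean decompositions of the primal graphs of these partitions can be combined into one of $G$. This takes time linear in $k\|G\|$ plus their total size.

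A family of disjoint subsets of $E$ is *$q$-solid* if, whenever $\lambda(F)<k$, either $F$ or $\overline F$ includes at most $q$ of its members.

For a partition into well-linked sets, it suffices to check unions of members. Indeed, for a well-linked $A$, submodularity gives $\min(\lambda(F\cup A),\lambda(F\setminus A))\le\lambda(F)$. So each member split by $F$ can be moved entirely to one side.

### 8.2 A hierarchy of well-linked sets

Put $q=2^{4k+2}$.

**Lemma 8.1.** *In time $2^{O(k)}(\|G\|+\|\mathcal T\|)$ one can compute a hierarchy of well-linked sets of order at most $2k$, with root $E$ and singleton leaves. The children of each non-leaf set partition it and form a $q$-solid family.*

*Proof.* Process the tree of (K3) from the bottom up. We partition each $E_t$ into at most $4^k$ well-linked sets, starting with singletons at the leaves.

Let $\mathcal Q_t$ be the union of the partitions of the children of $t$. In the hypergraph $\mathcal Q_t\cup\{\overline{E_t}\}$, start with the single part $\mathcal Q_t$ and split parts using (K2) until all are well-linked. The sum of $2^\lambda$ over the parts never increases. So there are at most $4^k$ parts, each of order at most $2k$. Their unions are well-linked by (K1). The children of such a union are the members of its part. We suppress nodes with only one child.

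To see that $\mathcal Q_t$ is solid, let $\lambda(F)<k$, where $F$ covers fewer than $2k$ vertices of $\bigcup_c\partial E_c$. Suppose that $F$ meets $E_c$. If it contains an internal component of $E_c$, then it covers $\partial E_c$. Otherwise it splits one, and then $\partial F$ has a vertex that occurs only in $E_c$. So $F$ meets at most $3\cdot4^k+k$ sets $E_c$. It therefore includes at most $(3\cdot4^k+k)4^k\le q$ members of $\mathcal Q_t$. ∎

### 8.3 Expanding the hierarchy

We maintain a tree of *pieces*. Each piece is a partition of $E$ into well-linked sets. We start with the piece $\{E\}$ and use two operations.

* An *expansion* replaces a member that came from the hierarchy by its children.
* A *split* divides a piece into two well-linked subfamilies of order less than $k$, each with at least two members. Each subfamily becomes a piece, with the union of the other as an extra member.

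By (K1), all members remain well-linked. Once the hierarchy is fully expanded, we have a tree as in (K4). In particular, there are at most $|E|$ splits. After each expansion, we split until all pieces are $q$-solid again. This takes two stages.

**Lemma 8.2.** *After a member of a $q$-solid piece is expanded into $p$ children, at most one split makes the resulting pieces $6kq$-solid. This takes time $2^{O(k)}p$.*

*Proof.* Let $\mathcal A_1$ and $\mathcal A_2$ be the old and the new members. Both families are $q$-solid. If either has fewer than $5kq$ members, no split is needed.

Otherwise call a subfamily $F$ *dividing* if $\lambda(F)<k$, $|F\cap\mathcal A_1|\le q$, and $|\mathcal A_2\setminus F|\le q$. If there is none, the piece is $2q$-solid. By solidity of the two families, $F$ is dividing exactly when
$$(2q+1)\lambda(F)+|F\mathbin\triangle\mathcal A_2|<(2q+1)k.$$
In that case, a minimizer of the left side is a dividing family of minimum order.

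To find it, give each member of $\mathcal A_2$ unit supply, each member of $\mathcal A_1$ a unit sink, and each vertex capacity $2q+1$. At most $3kq$ augmentations are needed. Each search stops at the first unsaturated member of $\mathcal A_1$, so it visits $O(p+kq)$ members.

The minimizer $F$ is well-linked. Otherwise one part of a violating bipartition contains more than $q$ members of $\mathcal A_2$. By solidity, that part is dividing, and it has smaller order. The symmetric argument applies to $\overline F$. Split along $F$. Each resulting piece consists of a subfamily of some $\mathcal A_i$ and at most $q+1$ other members. ∎

The second stage reduces $q'=6kq$ to $q$. Splitting never worsens solidity. We use the following observation.

**(S)** A subfamily of order less than $k$ with at least $2^k$ members on each side yields a split.

Indeed, while a side is not well-linked, take a violating bipartition and move its smaller part to the other side. Each such step lowers the order and at most halves a side. There are at most $k-1$ steps.

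Put $s=4kq'$. A piece is *large* if it has at least $3ks^2$ members, and *small* otherwise.

**Small pieces.** Let $\mathcal P$ be a small piece with more than $q$ members. Compute a $k$-lean decomposition of its primal graph by Lemma 4.3. Assign each member to a bag containing its border. Choose a bag $Y$ such that each branch at it receives at most half of the members.

A *bridge* is a class of members under connectivity through vertices outside $Y$. Its *attachments* are its vertices in $Y$. A bridge with at least two members has fewer than $k$ attachments and at most $|\mathcal P|/2$ members.

Suppose that the bridges with one common attachment set of size less than $k$ have at least $2^k$ members in total. Then some union of them has between $2^k$ and $|\mathcal P|/2$ members, and (S) applies.

Otherwise $\mathcal P$ is $q$-solid. To see this, let $\lambda(F)<k$. By leanness we may assume that $F$ covers fewer than $k$ vertices of $Y$. Then $F$ splits fewer than $k$ bridges, and the bridges it contains have at most $2^k$ different attachment sets. Hence $|F|\le(k+2^k)2^k\le q$.

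Thus, in time $2^{O(k)}$, we either split a small piece or certify that it is $q$-solid.

**Large pieces.** For a large $q'$-solid piece $\mathcal P$, form a graph $B$. It has the vertices of the hypergraph $\mathcal P$ and, for each member, a $k$-clique completely joined to its border.

For a subfamily $F$, let $D(F)$ consist of its cliques and the vertices occurring only in $F$. Then $N_B(D(F))=\partial F$. Conversely, if $|N_B(D)|<k$, let $F(D)$ consist of the members whose cliques meet $D$. No $k$-clique fits inside $N_B(D)$. Hence $\partial F(D)\subseteq N_B(D)$ and $|N_B[D]|\le3k|F(D)|$.

It follows that $B$ is $(s,k)$-unbreakable, so it is anchored in situation (b). Call $F$ *light* if $\lambda(F)<k$ and $|F|\le q'$. The two maps above send light families to light sets, and light sets to light families.

For a light $F$, (S) can be carried out in time $2^{O(k)}$. We test $F$ by (K2). If $\overline F$ is not well-linked, the larger part of a violating bipartition has a light complement. This complement is a superset of $F$ of smaller order. Lemma 5.1, applied to $(D(F),\emptyset)$, finds such a superset, and we use it in place of $F$.

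We store the closed chips of $B$ in a dictionary keyed by their neighborhoods. Chips with the same key $Y$ are distinct components of $B-Y$. Their union $D_Y$ is light by (L). Whenever $|F(D_Y)|\ge2^k$, we split using (S).

If no key has this property, then $\mathcal P$ is $q$-solid. Take a light $F$ and an inclusion-maximal light set $D\supseteq D(F)$. Every component $C$ of $D$ is a closed chip. Otherwise take a chip $C'\supsetneq C$ with no more neighbors. Since $N_B(D\cap C')\supseteq N_B(C)$, submodularity and (L) make $D\cup C'$ a larger light set. So $D$ is covered by the sets $D_Y$ with $Y\subseteq N_B(D)$, and $|F|<4^k\le q$.

It remains to maintain the dictionary. Suppose that $p$ members are added or removed, and that the piece is large and $q'$-solid both before and after. Call the vertices in their cliques and borders *affected*.

Lightness of $D$ depends only on $|N_B(D)|$ and $|N_B[D]|$. So the chips containing a vertex, and their neighborhoods, can change only if that vertex shares a chip with an affected vertex before or after the update. Lemma 5.2, applied to both versions, lists all such vertices and recomputes their closed chips in time $2^{O(k)}p$.

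*Proof of Main Lemma 4.4.* Expand the hierarchy of Lemma 8.1. After each expansion, apply Lemma 8.2 and then the second stage.

Consider an expansion into $p$ children, together with its split from Lemma 8.2. It changes $O(p+q)$ members of the old piece. It creates at most one further piece, which has $O(p+q)$ members. We build dictionaries from scratch for new large pieces and for pieces that have just become large. All of this costs $2^{O(k)}p$. Each split of the second stage costs $2^{O(k)}$. So the total time is $2^{O(k)}(\|G\|+\|\mathcal T\|)$.

The final pieces have $O(|E|)$ members in total, each with a border of size at most $2k$. A vertex cut of order less than $k$ in a primal graph induces a bipartition of the members of order less than $k$. By solidity, one side of the cut has fewer than $2kq+k$ vertices. So the primal graphs are $(3kq,k)$-unbreakable, and (K4) combines their $k$-lean decompositions. ∎
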